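\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Integrability of second derivatives for solutions\\ to nonconvex Hessian equations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every viscosity solution of a uniformly elliptic Hessian equation $F(D^2u)=0$ in dimension three belongs to $W^{2,1+\delta}_{\rm loc}$, with a universal estimate and an explicit $\delta>0$. The operator need not be convex, smooth or homogeneous, and its ellipticity ratio is arbitrary. In particular, viscosity solutions are strong solutions. We deduce a $W^{2,p}$ estimate, with $p>1$, for equations with VMO coefficients and sources in the critical space $L^3$. We also treat complex Hessian equations in $\mathbb C^3$. The proof builds, from the level set of $F$, an average of truncated determinants that is coercive on that level set.
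\end{abstract}

\section{Introduction}

This paper asks whether viscosity solutions of
\[
F(D^2u)=0\quad\text{in } B_1\subset\R^3
\]
have integrable second derivatives, when $F$ is a function of the eigenvalues of the Hessian and has no convexity. We show that they always do.

Let $\mathcal S(n)$ be the space of real symmetric matrices, with the operator norm. An operator is \emph{$(\lambda,\Lambda)$-elliptic} if it vanishes at the zero matrix and
\begin{equation}\label{ell}
\lambda\|P\|\le F(M+P)-F(M)\le\Lambda\|P\|\qquad\text{for all } M \text{ and all } P\ge0 .
\end{equation}
Enlarging $\Lambda$ if necessary, we assume $K:=\Lambda/\lambda\ge3$. Constants that depend only on $\lambda$ and $\Lambda$ are called \emph{universal}. We call $F$ a \emph{Hessian operator} if $F(OMO^t)=F(M)$ for all orthogonal $O$. Examples are the rotation invariant Isaacs operators, such as weighted sums of the ordered eigenvalues with positive weights.

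Solutions of $F(D^2u)=0$ are $C^{1,\alpha}$ in every dimension, see \cite{CC}. They are $C^{2,\alpha}$ in the plane, by Nirenberg \cite{N}, and when $F$ is convex or concave, by Evans and Krylov \cite{E,K1}. The second order theory for $F(X,D^2u)=f$ takes such information as a hypothesis. Caffarelli's $W^{2,p}$ estimate \cite{C} assumes $C^{1,1}$ estimates for the frozen equation. Pimentel and Teixeira \cite{PT} assume them for the recession operator. Teixeira \cite{T} finds the optimal moduli of continuity of $u$ for general operators, but his result on second derivatives assumes $C^{2,\epsilon}$ estimates. The same paper points to the regularity of the homogeneous equation as a major open question.

These hypotheses can fail. Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV,NV} constructed nonclassical solutions of Hessian equations in dimension five. Chu \cite{Chu} obtained large singular sets for general operators in that dimension, and Kim \cite{Kim} found singular solutions in dimension four.

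For $n\ge3$, the general integrability result for second derivatives is Lin's $W^{2,\varepsilon}$ estimate \cite{L}. Its exponent is very small, and for supersolutions it must tend to zero as $K\to\infty$, see \cite{ASS,M,NT}. Solutions are twice differentiable almost everywhere \cite{Tr}, with a $W^{3,\varepsilon}$ bound \cite{ASS}. None of this shows that the distributional Hessian is a function, or even a measure. Linearization does not help either. Le, Sun and Tran \cite{LST} proved that solutions of linear uniformly elliptic equations in $\R^3$ do not even satisfy a $W^{1,1}$ estimate.

Our main result is Theorem \ref{main}: if $F$ is any $(\lambda,\Lambda)$-elliptic Hessian operator on $\mathcal S(3)$ and $F(D^2u)=0$ in $B_1$, then
\[
\|u\|_{W^{2,1+\delta}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},\qquad \delta=(2K)^{-8},
\]
with $C$ universal. Thus the exponent stays above $1$ however large the ellipticity ratio is. We know of no earlier $W^{2,1}$ estimate for this class of equations.

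Theorem \ref{CZ} extends the result to the setting of \cite{C,T}. If the coefficients oscillate little around operators that are Hessian in some linear coordinates, then
\[
\|u\|_{W^{2,p}(B_{1/2})}\le C\left\{\|u\|_{L^\infty(B_1)}+\|f\|_{L^3(B_1)}\right\}
\]
for a universal $p>1$. No a priori estimate is assumed for the frozen equations. This applies to uniformly elliptic curvature equations for hypersurfaces of $\R^4$. Theorem \ref{complex} gives $W^{2,1+\delta}$ regularity for complex Hessian equations in $\mathbb C^3$, that is, in six real variables.

Let us describe the method. Write $\sigma_k$ for the elementary symmetric functions of the eigenvalues. Integration by parts controls $D^2u$ in two classical situations. One is the Cordes condition \cite{Co}, where $\sigma_2(D^2u)\le-c\|D^2u\|^2$. The other is when $\pm\sigma_1(D^2u)\ge c\|D^2u\|$. See \cite{GRS} for related estimates for Hessians constrained to cones. A general Hessian operator is in neither situation, and it may pass from one behavior to another at infinitely many scales.

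We therefore use a family of functions $\phi_s$ that connects $\sigma_2$ with $\pm\sigma_1$. Up to affine terms, they are the truncated determinants whose quasiconvexity was proved by \v Sver\'ak \cite{S}, see also \cite{FZ}. The new ingredient is Lemma \ref{calib}: some average of the $\phi_s$, adapted to $F$, is bounded by $1-c\|M\|$ on $\{F=0\}$, away from the origin. Its proof compares \emph{pairs} of matrices on this level set. This information is absent in the linear problem, and it is the information that underlies the counterexamples in \cite{NTV,NV}.

We do not settle the $W^{2,1}$ question for general anisotropic operators in dimension three. We also make no claim about classical regularity, or about the best value of $\delta$.

\section{A Caccioppoli inequality for truncated determinants}

Set $\det^+N=\det N$ if $N\ge0$, and $\det^+N=0$ otherwise. For $M\in\mathcal S(3)$ and real $s\ne0$, define
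\[
\phi_s(M):=s^2\left[{\det}^+\Big(I-\frac Ms\Big)-1+\frac{\tr M}{s}\right],\qquad \phi_\infty(M):=\sigma_2(M).
\]
This is continuous in $(1/s,M)$, with the convention $1/\infty=0$. Moreover,
\[
\phi_{-s}(M)=\phi_s(-M),\qquad \phi_{ts}(M)=t^2\phi_s(M/t)\quad(t>0).
\]

We denote the eigenvalues of $M$ by $x\ge y\ge -z$, and those of $M'$ by $x'\ge y'\ge-z'$. If $x,z\ge0$, then $\|M\|=\max\{x,z\}$ and
\begin{equation}\label{phi}
\phi_s(M)=\begin{cases} s\sigma_1-s^2,& s\in[-z,x],\\ \sigma_2-\sigma_3/s,& s\notin[-z,x],\end{cases}
\end{equation}
where $\sigma_1=x+y-z$, $\sigma_2=xy-xz-yz$ and $\sigma_3=-xyz$. For such matrices,
\begin{equation}\label{upper}
\phi_s(M)\le\|M\|^2 .
\end{equation}
Indeed, $s\sigma_1-s^2\le\sigma_1^2/4\le\|M\|^2$. For $s>x$ we have $\phi_s=xy-xz-yz(1-x/s)$, which is at most $xy$ if $y\ge0$ and at most $|y|z$ if $y<0$. The case $s<-z$ is symmetric.

The next lemma is Alexandrov's contact set argument, carried to second order in $1/s$. The point is that the bound does not depend on $s$.

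\begin{lemma}\label{cacc}
Let $v\in W^{2,3}(\R^3)$ be compactly supported and $L$-Lipschitz, and let $0\le\eta\in C_c^\infty(B_1)$. Then, for every $s\ne0$, including $s=\infty$,
\[
\int\eta\,\phi_s(D^2v)\,dX\ge -C\|D^2\eta\|_{L^\infty}L^2,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We have $|\phi_s(M)|\le C(\|M\|^2+\|M\|^3/|s|)$. By mollification and dominated convergence, we may assume that $v$ is smooth and $s$ is finite. Replacing $v$ by $-v$, we may assume $s>0$. The function
\[
v^s(Y):=\max_X\Big\{v(X)-\frac s2|X-Y|^2\Big\}
\]
is $L$-Lipschitz and satisfies $0\le v^s-v\le L^2/(2s)$.

Let $Y$ be a point of differentiability of $v^s$, and let $X$ be a maximizer. Then
\[
\nabla v^s(Y)=s(X-Y)=\nabla v(X),\qquad I-D^2v(X)/s\ge0 .
\]
So $X=Y+\nabla v^s(Y)/s$ is a preimage of $Y$ under the map $X\mapsto X-\nabla v(X)/s$, and the differential of this map is nonnegative at $X$. The area formula gives
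\[
\int\eta\,{\det}^+\Big(I-\frac{D^2v}s\Big)dX\ge\int_{B_1}\eta\Big(Y+\frac{\nabla v^s(Y)}{s}\Big)dY .
\]
By Taylor's formula and an integration by parts, the right side is at least
\[
\int\eta\,dY-\frac1s\int v^s\Delta\eta\,dY-\frac{|B_1|\,\|D^2\eta\|_{L^\infty}L^2}{2s^2}.
\]
Since $\int\eta\Delta v=\int v\Delta\eta$, we obtain
\[
\int\eta\,\phi_s(D^2v)\ge s\int(v-v^s)\Delta\eta-\tfrac12|B_1|\,\|D^2\eta\|_{L^\infty}L^2 .
\]
The bound on $v^s-v$ concludes the proof.
\end{proof}

\section{Calibrating the level set}\label{seccal}

In this section $F$ is a $(\lambda,\Lambda)$-elliptic Hessian operator on $\mathcal S(3)$, and $\Sigma:=\{F=0\}$. If $M\in\Sigma\setminus\{0\}$, then \eqref{ell}, applied to the positive and negative parts of $M$, gives
\begin{equation}\label{ratio}
x,z>0,\qquad z/K\le x\le Kz .
\end{equation}
We attach to $M$ the two numbers
\[
p:=\max\{y,\,z/K\},\qquad q:=\max\{-y,\,x/K\}.
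\]
They satisfy $0<p\le x$, $0<q\le z$ and $-q\le y\le p$. The numbers attached to $M'$ are denoted by $p'$ and $q'$.

\begin{lemma}\label{order}
Let $M,M'\in\Sigma\setminus\{0\}$.
\begin{enumerate}
\item[(a)] If $x'\le x$ and $z'\ge z$, then $y'\ge y$, $p'\ge p$ and $q'\le q$.
\item[(b)] If $z'\ge z$, then $x'\ge p$. If $x'\ge x$, then $z'\ge q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance, both $\operatorname{diag}(x,y,-z)$ and $\operatorname{diag}(x',y',-z')$ lie in $\Sigma$. If $y'<y$ in (a), their difference is nonnegative and nonzero, against \eqref{ell}. The inequalities for $p'$ and $q'$ follow from $y'\ge y$.

For (b), let $z'\ge z$. Either $x'\ge x\ge p$, or (a) applies and $x'\ge p'\ge p$. The other assertion is symmetric.
\end{proof}

Let $\mathbb P:=\{s\in\R:|s|\ge1\}\cup\{\infty\}$. The map $s\mapsto1/s$ identifies it with the compact interval $[-1,1]$.

\begin{lemma}[Calibration Lemma]\label{calib}
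There is a probability measure $\pi$ on $\mathbb P$ such that
\begin{equation}\label{caleq}
\int\phi_s(M)\,d\pi(s)\le1-\frac{\|M\|}{4K^4}
\end{equation}
for every $M\in\Sigma$ with $x,z\ge1$.
\end{lemma}

\begin{proof}
For a fixed $M$, condition \eqref{caleq} defines a closed subset of the weakly compact set of probability measures on $\mathbb P$. It therefore suffices to treat a finite set $\mathcal A$ of such matrices. We place the atoms of $\pi$ one at a time, and we record the atoms already placed in a quadratic polynomial.

\medskip\noindent\emph{Step 1. High and low matrices.}
Consider a polynomial $\kappa(t)=at^2+2bt+c$ with $a>0>c$. Write its roots as $\xi-\rho<0<\xi+\rho$. Its discriminant and its polar form are
\[
D=b^2-ac=a^2\rho^2,
\]
\[
\kappa[t_1,t_2]=at_1t_2+b(t_1+t_2)+c=a\big((t_1-\xi)(t_2-\xi)-\rho^2\big).
\]
We say that $M\in\mathcal A$ is
\begin{itemize}
\item \emph{high} for $\kappa$ if $p-z>\xi$ and $\kappa[x,p-z]>0$;
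\item \emph{low} for $\kappa$ if $x-q<\xi$ and $\kappa[x-q,-z]>0$.
\end{itemize}
The substitution $M\mapsto-M$, $F\mapsto-F(-\,\cdot)$, $\kappa(t)\mapsto\kappa(-t)$ exchanges $x$ with $z$, $p$ with $q$, and high with low. This is the symmetry invoked below.

If $M$ is neither high nor low, then
\begin{equation}\label{good}
\kappa[x,p-z]\le0\quad\text{and}\quad\kappa[x-q,-z]\le0 .
\end{equation}
Indeed, suppose $\kappa[x,p-z]>0$. Then $x-\xi$ and $p-z-\xi$ have the same sign, which is negative because $M$ is not high. Decreasing both arguments increases the polar form, so $\kappa[x-q,-z]>0$ and $x-q<\xi$. Hence $M$ is low, a contradiction. The second inequality is symmetric.

We shall construct points $s_k\in\mathbb P$, masses $m_k>0$, and sets $\mathcal A=S_0\supset S_1\supset\cdots$, where
\[
S_k=\{M\in\mathcal A: s_k\in[-z,x]\}\quad(k\ge1).
\]
We set
\[
\kappa_k(t)=t^2-1-\sum_{i\le k}m_i(t-s_i)^2,
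\]
and attach the index $k$ to the quantities $a,b,c,\xi,\rho,D$ of $\kappa_k$. The induction hypothesis is the following.

\begin{quote}
$(H_k)$\quad We have $a_k>0$ and $D_k\ge1$. If $M\in S_k$ is high for $\kappa_k$, then $\kappa_k(-z)\ge0$ and $\{M'\in\mathcal A:z'\ge z\}\subset S_k$. If $M\in S_k$ is low for $\kappa_k$, then $\kappa_k(x)\ge0$ and $\{M'\in\mathcal A:x'\ge x\}\subset S_k$.
\end{quote}
Since $x,z\ge1$ on $\mathcal A$, $(H_0)$ holds. We stop as soon as $S_k$ has no high or low member for $\kappa_k$.

\medskip\noindent\emph{Step 2. Choice of a pivot.}
Suppose that we do not stop at stage $k$. We claim that there is a \emph{pivot} $M\in S_k$ of one of two kinds. Either $M$ is high, and $z'\ge z$ for every high or low $M'\in S_k$. Or $M$ is low, and $x'\ge x$ for every high or low $M'\in S_k$.

This is clear if only one type occurs in $S_k$. Otherwise, let $M$ be a high member with least $z$, and let $M'$ be a low member with least $x'$. Then
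\[
p-z>\xi_k>x'-q',
\]
so $q'>z$ or $p>x'$. In the first case, every low $M''\in S_k$ has $x''\ge x'$, hence $z''\ge q'>z$ by Lemma \ref{order}(b). Thus $M$ is a pivot. In the second case, by symmetry, $M'$ is a pivot.

\medskip\noindent\emph{Step 3. The inductive step.}
By symmetry we may assume that the pivot $M$ is high. (A low pivot leads to $s_{k+1}=x$.) Set
\[
s_{k+1}:=-z,\qquad m_{k+1}:=\frac{\kappa_k[x,p-z]}{(x+z)\,p}>0 .
\]
Then $\kappa_{k+1}=\kappa_k-m_{k+1}(t+z)^2$ satisfies $\kappa_{k+1}[x,p-z]=0$. By $(H_k)$, the set $S_{k+1}=\{M'\in\mathcal A: z'\ge z\}$ is contained in $S_k$. By the choice of the pivot,
\begin{equation}\label{keep}
S_{k+1}\text{ contains every member of $S_k$ that is high or low for }\kappa_k .
\end{equation}

Since $\kappa_k(-z)\ge0$, we have $-z<\xi_k$. Therefore $0<x-\xi_k<x+z$ and $0<p-z-\xi_k<p$. It follows that $m_{k+1}<a_k$, that is, $a_{k+1}>0$. A direct computation gives
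\begin{equation}\label{disc}
D_{k+1}=D_k+m_{k+1}\,\kappa_k(-z)\ge D_k\ge1 .
\end{equation}

As $m$ runs from $0$ to $m_{k+1}$, the polar form of $\kappa_k-m(t+z)^2$ at $(x,p-z)$ stays nonnegative. So the midpoint of the roots never equals $p-z$, and by continuity
\begin{equation}\label{mid}
\xi_{k+1}<p-z\le x .
\end{equation}
Hence $\kappa_{k+1}(x)\ge\kappa_{k+1}[x,p-z]=0$. Also $\kappa_{k+1}(-z)=\kappa_k(-z)\ge0$. Both roots of $\kappa_{k+1}$ thus lie in $[-z,x]$, and \eqref{ratio} yields
\begin{equation}\label{radius}
\rho_{k+1}\le\frac{x+z}2\le K|s_{k+1}| .
\end{equation}

We now check the rest of $(H_{k+1})$. Let $M'\in S_{k+1}$, so that $z'\ge z$. If $M'$ is high for $\kappa_{k+1}$, both requirements follow at once from $z'\ge z$. Suppose that $M'$ is low for $\kappa_{k+1}$. By \eqref{mid}, $x'-q'<p-z$. Lemma \ref{order}(b) gives $x'\ge p$, and therefore
\[
q'>z .
\]
If $x'\le x$, Lemma \ref{order}(a) would give $q'\le q\le z$. Hence $x'>x$, and $\kappa_{k+1}(x')\ge0$. Finally, if $M''\in\mathcal A$ and $x''\ge x'$, Lemma \ref{order}(b) gives
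\begin{equation}\label{strict}
z''\ge q'>z ,
\end{equation}
so $M''\in S_{k+1}$. This proves $(H_{k+1})$.

\medskip\noindent\emph{Step 4. The measure and its tail.}
After a step with high pivot $M$, the polar form vanishes at $(x,p-z)$. Further steps with high pivots, which have $z'\ge z$, only decrease this value. The first later step with a low pivot removes $M$ from the sets $S_k$, by \eqref{strict}. Thus no matrix is a high pivot twice. By symmetry, none is a low pivot twice. The construction therefore stops at some stage $N$. Since $a_k=1-\sum_{i\le k}m_i>0$,
\[
\pi:=\sum_{i=1}^Nm_i\delta_{s_i}+a_N\delta_\infty
\]
is a probability measure on $\mathbb P$. We claim that
\begin{equation}\label{tail}
\pi(\{|s|\ge r\})\ge\frac1{Kr}\qquad\text{for all } r\ge1 .
\end{equation}
This is clear if no atom has $|s_i|<r$. Otherwise, let $k$ be the last index with $|s_k|<r$. By \eqref{disc} and \eqref{radius},
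\[
\pi(\{|s|\ge r\})\ge a_k=\frac{\sqrt{D_k}}{\rho_k}\ge\frac1{Kr}.
\]

\medskip\noindent\emph{Step 5. Conclusion.}
Fix $M\in\mathcal A$, and let $k$ be the last index with $M\in S_k$. By \eqref{keep}, or by the stopping rule if $k=N$, the matrix $M$ is neither high nor low for $\kappa_k$. So \eqref{good} holds for $\kappa_k$.

Because the sets $S_i$ are nested, the atoms of $\pi$ in $[-z,x]$ are exactly $s_1,\dots,s_k$. Let $J:=\mathbb P\setminus[-z,x]$. Then
\[
a_k=\pi(J),\qquad b_k=\sum_{i\le k}m_is_i,\qquad c_k=-1-\sum_{i\le k}m_is_i^2 .
\]
By \eqref{phi}, $\int\phi_s(M)\,d\pi-1=g(y)$, where $g$ is the affine function
\[
g(w):=c_k+b_k(x+w-z)+a_k(xw-xz-wz)+xwz\int_J\frac{d\pi(s)}s .
\]
Regrouping the terms in two ways, we find
\begin{align*}
g(p)&=\kappa_k[x,p-z]-pz\int_J\Big(1-\frac xs\Big)d\pi(s),\\
g(-q)&=\kappa_k[x-q,-z]-qx\int_J\Big(1+\frac zs\Big)d\pi(s).
\end{align*}
Both integrands are positive on $J$, and both are at least $1/2$ where $|s|\ge2\|M\|$. By \eqref{tail}, both integrals are at least $1/(4K\|M\|)$. By \eqref{ratio}, $pz\ge z^2/K\ge\|M\|^2/K^3$, and the same bound holds for $qx$. In view of \eqref{good}, $g(p)$ and $g(-q)$ are at most $-\|M\|/(4K^4)$. Since $-q\le y\le p$, so is $g(y)$.
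\end{proof}

\begin{remark}
Dimension three enters through the two formulas for $g$ in Step 5. There is a single middle eigenvalue, and the cubic term can be absorbed with a favorable sign. This leaves a problem about quadratic polynomials, whose discriminant never decreases.
\end{remark}

\section{$W^{2,1+\delta}$ regularity estimates}\label{secmain}

We first prove an a priori estimate. Its last step is the usual passage from a tail inequality to higher integrability, as in Gehring's lemma or in \cite{DFS}. Throughout this section, $\delta:=(2K)^{-8}$.

\begin{lemma}\label{apriori}
Let $F$ be a $(\lambda,\Lambda)$-elliptic Hessian operator on $\mathcal S(3)$. Let $u\in W^{2,3}(B_{3/4})$ satisfy $F(D^2u)=0$ almost everywhere and $|u|+|\nabla u|\le1$. Then
\[
\int_{B_{1/2}}\|D^2u\|^{1+\delta}\,dX\le C,
\]
with $C$ universal.
\end{lemma}

\begin{proof}
Fix $t\ge1$. Apply Lemma \ref{calib} to the operator $F(t\,\cdot)/t$, and call the resulting measure $\pi_t$. Set
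\[
\Psi_t(M):=\int\phi_{ts}(M)\,d\pi_t(s)=t^2\int\phi_s(M/t)\,d\pi_t(s),
\]
and let $\tau:=8K^4t$ and $\Gamma:=64K^8$. By \eqref{upper}, $\Psi_t(M)\le\|M\|^2$ on $\Sigma$. If $M\in\Sigma$ and $\|M\|>\tau$, then $x,z\ge t$, and \eqref{caleq} gives
\[
\Psi_t(M)\le t^2-\frac{t\|M\|}{4K^4}\le-\frac{\tau\|M\|}{\Gamma}.
\]

Take $0\le\eta\in C_c^\infty(B_{2/3})$ with $\eta=1$ on $B_{1/2}$. Apply Lemma \ref{cacc} to the product of $u$ with a cutoff that equals $1$ on $B_{2/3}$, and average with respect to $\pi_t$. This gives $\int\eta\Psi_t(D^2u)\ge-C$. Writing $\omega:=\|D^2u\|$, we conclude that
\[
\frac\tau\Gamma\int_{\{\omega>\tau\}}\eta\,\omega\le\int_{\{\omega\le\tau\}}\eta\,\omega^2+C
\qquad\text{for all }\tau\ge\tau_0:=8K^4 .
\]
Multiply by $\Gamma\tau^{\delta-2}$ and integrate over $\tau\in(\tau_0,\infty)$. By Fubini's theorem,
\[
\frac1\delta\int\eta\,\omega\,(\omega^\delta-\tau_0^\delta)\le\frac{\Gamma}{1-\delta}\int\eta\,\omega^{1+\delta}+C .
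\]
These integrals are finite. Since $1/\delta=4\Gamma$ and $1/(1-\delta)\le2$, we get
\[
\int\eta\,\omega^{1+\delta}\le2\tau_0^\delta\int\eta\,\omega+C .
\]
Young's inequality finishes the proof.
\end{proof}

To reach viscosity solutions, we modify $F$ on large matrices, in the spirit of \cite{K2,PT}.

\begin{theorem}\label{main}
Let $F$ be a $(\lambda,\Lambda)$-elliptic Hessian operator on $\mathcal S(3)$, and let $u$ be a bounded viscosity solution of $F(D^2u)=0$ in $B_1\subset\R^3$. Then $u\in W^{2,1+\delta}_{\rm loc}(B_1)$, the equation holds almost everywhere, and
\[
\|u\|_{W^{2,1+\delta}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},
\]
with $C$ universal.
\end{theorem}

\begin{proof}
For $R>0$, let
\[
F_R(M):=\max\big\{\min\{F(M),\,\lambda\tr M+R\},\ \lambda\tr M-R\big\}.
\]
Since $\Lambda\ge3\lambda$, this is a $(\lambda,\Lambda)$-elliptic Hessian operator. It converges to $F$ locally uniformly as $R\to\infty$.

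By Perron's method \cite{CIL}, there is a viscosity solution $u_R$ of $F_R(D^2u_R)=0$ in $B_{7/8}$ with $u_R=u$ on the boundary. The functions $u_R$ are equicontinuous up to the boundary \cite[Proposition 4.14]{CC}. By stability and uniqueness \cite[Proposition 2.9, Corollary 5.4]{CC}, they converge uniformly to $u$. The maximum principle and the $C^{1,\alpha}$ estimate \cite[Corollary 5.7]{CC} give
\[
|u_R|+|\nabla u_R|\le C\|u\|_{L^\infty(B_1)}\quad\text{in }B_{3/4}.
\]

Since $|F_R-\lambda\tr|\le R$, we have $|\Delta u_R|\le R/\lambda$ in the viscosity sense, and hence in the sense of distributions. Therefore $u_R\in W^{2,p}_{\rm loc}(B_{7/8})$ for every $p<\infty$, and $u_R$ solves its equation almost everywhere.

Dividing a solution by a positive constant keeps the operator in the same class. So Lemma \ref{apriori} gives $\|u_R\|_{W^{2,1+\delta}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}$, uniformly in $R$. We let $R\to\infty$, and obtain the local statement by scaling.

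Finally, $u$ has a second order expansion at almost every point \cite{Tr}. The equation holds at those points, and the pointwise Hessian agrees almost everywhere with the distributional one.
\end{proof}

\begin{remark}
If $F$ is also odd, the conclusion holds in $W^{2,2}$. Indeed, Lemma \ref{order}(a), applied to $M$ and $-M$, gives $y(x-z)\le0$ on $\Sigma$. Hence $\sigma_2\le-xz\le-\|M\|^2/K$ on $\Sigma$. The operators $F_R$ are odd as well, so Lemma \ref{cacc} with $s=\infty$ bounds $D^2u_R$ in $L^2$.
\end{remark}

\section{Variable coefficients and sources in $L^3$}

We now combine Theorem \ref{main} with the perturbation method of \cite{C,CP}. Let $\mathcal I$ be the class of $(\lambda,\Lambda)$-elliptic operators $G$ on $\mathcal S(3)$ such that $M\mapsto G(AMA^t)$ is a Hessian operator for some invertible $A$.

For such $G$, the value $G(Ae\otimes Ae)$ is the same for all unit vectors $e$. By \eqref{ell}, the condition number of $A$ is then at most $\sqrt K$. Hence $\mathcal I$ is compact for locally uniform convergence. It is also invariant under $G\mapsto G(t\,\cdot)/t$. After a linear change of variables, Theorem \ref{main} applies to every $G\in\mathcal I$ with the exponent
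\[
p_0:=1+(2K^2)^{-8}.
\]

In this section $F(X,M)$ is continuous and $(\lambda,\Lambda)$-elliptic for each $X$, and $f\ge0$ is continuous. We consider viscosity solutions of the two inequalities
\begin{equation}\label{ineq}
-f(X)\le F(X,D^2u)\le f(X).
\end{equation}
The distance from $F$ to an operator $G\in\mathcal I$ is measured by
\[
\beta_G(X):=\sup_{M\ne0}\frac{|F(X,M)-G(M)|}{\|M\|}.
\]
We write $S^*(g)$ for the Pucci class of \cite{CC}, with constants $\lambda/3$ and $\Lambda$, and $\mathbf M$ for the Hardy--Littlewood maximal operator. If $P$ is a quadratic polynomial, \eqref{ineq} implies
\begin{equation}\label{pucci}
u-P\in S^*\big(f+|F(\cdot,D^2P)|\big).
\end{equation}

Let $\Theta_\Omega(v)(X)$ be the least $A\ge0$ for which some affine $\ell$ satisfies $|v(Y)-\ell(Y)|\le A|Y-X|^2$ for all $Y\in\Omega$. We use the $W^{2,\varepsilon}$ estimate \cite[Section 7.1]{CC} in the following form. If $w\in S^*(g)$ in $B_1$, then
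\begin{equation}\label{lin}
|\{\Theta_{B_1}(w)>t\}\cap B_{3/4}|\le Ct^{-\varepsilon_0}\big(\|w\|_{L^\infty(B_1)}+\|g\|_{L^3(B_1)}\big)^{\varepsilon_0},
\end{equation}
with $C$ and $\varepsilon_0>0$ universal.

We also need a gluing property. Let $B_{2r}(X_0)\subset\Omega$ and $X\in B_r(X_0)$. Suppose that $\Theta_{B_{2r}(X_0)}(v)(X)\le A$, and that $|v(Y)-\ell_0(Y)|\le A(r+|Y-X_0|)^2$ in $\Omega$ for some affine $\ell_0$. Then
\begin{equation}\label{glue}
\Theta_\Omega(v)(X)\le C_*A,
\end{equation}
for an absolute constant $C_*\ge1$. Indeed, let $\ell$ be the affine function at $X$. Then $|\ell-\ell_0|\le18Ar^2$ on $B_{2r}(X_0)$. Outside this ball, $|\ell-\ell_0|\le9Ar|Y-X_0|$ and $|Y-X|\ge|Y-X_0|/2\ge r$.

\begin{lemma}\label{frozen}
Let $G\in\mathcal I$, and let $G(D^2h)=0$ and $|h|\le1$ in $B_4$. Then, for a universal $C_0$ and all $N>0$,
\[
|\{\Theta_{B_4}(h)>N\}\cap B_1|\le C_0N^{-p_0}.
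\]
\end{lemma}

\begin{proof}
The function $g:=\|D^2h\|\chi_{B_3}$ is universally bounded in $L^{p_0}$. Let $X\in B_1$ and $r\le1$. By Poincar\'e's inequality there is an affine $\ell_r$ such that the mean of $|h-\ell_r|$ on $B_{2r}(X)$ is at most $Cr^2\mathbf Mg(X)$. The local maximum principle \cite[Theorem 4.8]{CC} gives the same bound for $\sup_{B_r(X)}|h-\ell_r|$. Summing over dyadic radii, we obtain $\Theta_{B_4}(h)(X)\le C(1+\mathbf Mg(X))$. Since $p_0>1$, the maximal theorem applies.
\end{proof}

\begin{lemma}\label{approx}
There is a universal $C_1$ with the following property. Given $N\ge3C_*$, there is $\vartheta>0$, depending only on $N,\lambda,\Lambda$, such that if \eqref{ineq} holds in $B_4$, $|u|\le1$, and
\[
\|f\|_{L^3(B_4)}+\|\beta_G\|_{L^3(B_4)}\le\vartheta\quad\text{for some }G\in\mathcal I,
\]
then $|\{\Theta_{B_4}(u)>N\}\cap B_1|\le C_1N^{-p_0}$.
\end{lemma}

\begin{proof}
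Let $C_1:=2C_0(3C_*)^{p_0}$ and $\nu:=N/(3C_*)\ge1$. Suppose that the conclusion fails for $u_j,F_j,f_j,G_j$ with $\vartheta_j\to0$. By the interior H\"older estimate, we may assume $u_j\to h$ and $G_j\to G\in\mathcal I$ locally uniformly.

For each quadratic polynomial $P$, we have $F_j(\cdot,D^2P)\to G(D^2P)$ in $L^3$. If $G(D^2P)\le0$, the Alexandrov--Bakelman--Pucci estimate for $u_j-P$ shows that $h-P$ has no strict local maximum. The same argument applies to minima. Thus $G(D^2h)=0$.

Let $E$ be the set of points of $B_1$ where $\Theta_{B_4}(h)\le\nu$ and $h$ has a second order expansion. By Lemma \ref{frozen} and \cite{Tr}, $|B_1\setminus E|\le C_0\nu^{-p_0}$. Fix $\epsilon\in(0,1)$. By Vitali's theorem, we can cover $E$, up to measure $\epsilon$, by finitely many disjoint balls $B_r(X_0)\subset B_1$ with $X_0\in E$ and
\[
|h-P|\le\epsilon r^2\quad\text{in }B_{2r}(X_0).
\]
Here $P$ is the Taylor polynomial of $h$ at $X_0$. It satisfies $G(D^2P)=0$ and $\|D^2P\|\le2\nu$.

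Fix one of these balls and take $j$ large. By \eqref{pucci}, the function $(2r)^{-2}(u_j-P)(X_0+2r\,\cdot)$ belongs to $S^*(g_j)$ in $B_1$, with $\|g_j\|_{L^3}\le\epsilon$. It is also bounded by $\epsilon$. By \eqref{lin}, we have $\Theta_{B_{2r}(X_0)}(u_j)\le\nu+1$ on $B_r(X_0)$, outside a set of measure $C\epsilon^{\varepsilon_0}r^3$.

Moreover, $|u_j-h|\le r^2$ in $B_2$ and $|u_j-h|\le2$ in $B_4$. So, with $\ell_0$ the tangent plane of $h$ at $X_0$,
\[
|u_j(Y)-\ell_0(Y)|\le(\nu+2)(r+|Y-X_0|)^2\quad\text{in }B_4 .
\]
By \eqref{glue}, $\Theta_{B_4}(u_j)\le C_*(\nu+2)\le N$ on $B_r(X_0)$, outside the same set. Adding over the balls,
\[
\limsup_{j\to\infty}|\{\Theta_{B_4}(u_j)>N\}\cap B_1|\le\tfrac12C_1N^{-p_0}+\epsilon+C\epsilon^{\varepsilon_0}.
\]
This is a contradiction for small $\epsilon$.
\end{proof}

\begin{theorem}\label{CZ}
Let $1<p<p_0$. There are $\vartheta_0>0$ and $C$, depending only on $p,\lambda,\Lambda$, with the following property. Assume that for every ball $B\subset B_1$ there is $G\in\mathcal I$ with
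\[
\frac1{|B|}\int_B\beta_G^3\,dX\le\vartheta_0^3 .
\]
Then every viscosity solution of \eqref{ineq} in $B_1\subset\R^3$ satisfies
\[
\|u\|_{W^{2,p}(B_{1/2})}\le C\left\{\|u\|_{L^\infty(B_1)}+\|f\|_{L^3(B_1)}\right\}.
\]
\end{theorem}

\begin{proof}
Normalize so that $\|u\|_{L^\infty}+\|f\|_{L^3}\le1$, extend $f$ by zero, and write $\Theta:=\Theta_{B_1}(u)$. Fix $N\ge3C_*$ so large that
\[
L:=49C_*N\quad\text{and}\quad\epsilon:=C_1N^{-p_0}\quad\text{satisfy}\quad\epsilon L^p\le\tfrac12 .
\]
Let $Q_0$ be a cube of side $1/20$ centered in $B_{1/2}$. For a small $\gamma>0$, set
\[
A_t:=\{\Theta>t\}\cap Q_0,\qquad E_t:=\{\mathbf M(f^3)>(\gamma t)^3\}\cap Q_0 .
\]

Let $Q$ be a proper dyadic subcube of $Q_0$, with side $r$ and center $X_0$. Suppose that its parent contains a point $Z\notin A_t\cup E_t$. Then $|Z-X_0|\le3r$, and $|u-\ell|\le t|\cdot-Z|^2$ in $B_1$ for some affine $\ell$. The function
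\[
v(Y):=\frac{(u-\ell)(X_0+rY)}{49\,tr^2}
\]
is bounded by $1$ in $B_4$. It solves \eqref{ineq} with the operator $F(X_0+rY,49tM)/(49t)$, and with a source of $L^3$ norm at most $C\gamma$. If $\gamma$ and $\vartheta_0$ are small, Lemma \ref{approx} applies to $v$. Together with \eqref{glue}, it gives $|A_{Lt}\cap Q|\le\epsilon|Q|$.

By \eqref{lin}, $|A_t|\le\epsilon|Q_0|$ for all $t\ge t_0$, with $t_0=t_0(p,\lambda,\Lambda)$. The Calder\'on--Zygmund lemma \cite[Lemma 4.2]{CC} and the weak type bound for $\mathbf M$ now yield
\[
|A_{Lt}|\le\epsilon\big(|A_t|+|E_t|\big)\le\epsilon|A_t|+Ct^{-3}\qquad(t\ge t_0).
\]
Since $\epsilon L^p\le1/2$ and $p<3$, it follows that $\sum_kL^{kp}|A_{L^kt_0}|\le C$. Hence $\|\Theta\|_{L^p(Q_0)}\le C$. The second difference quotients of $u$ are bounded by $2\Theta$, and $p>1$. The estimate follows by covering $B_{1/2}$ with such cubes.
\end{proof}

\begin{corollary}
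Let $G$ be a $(\lambda,\Lambda)$-elliptic Hessian operator on $\mathcal S(3)$. Let $u\in C^1(B_1)$ be a viscosity solution of $G(\mathrm{II})=f$, where $\mathrm{II}$ is the shape operator of the graph of $u$ in $\R^4$ and $f$ is continuous. Then $u\in W^{2,1}_{\rm loc}(B_1)$. In particular, the principal curvatures are locally integrable.
\end{corollary}

\begin{proof}
The equation reads $G(A(X)D^2u\,A(X))=f$, where
\[
A=(1+|\nabla u|^2)^{-1/4}(I+\nabla u\otimes\nabla u)^{-1/2}
\]
is continuous and invertible. Near any point, the frozen operators belong to $\mathcal I$ for suitable ellipticity constants. Their oscillation is small on small balls, so Theorem \ref{CZ} applies there.
\end{proof}

\section{Complex Hessian equations}

Section \ref{seccal} concerns only triples of eigenvalues. It therefore applies without change to unitarily invariant operators on Hermitian $3\times3$ matrices. We write $Hu=(u_{i\bar j})$ for the complex Hessian in $\mathbb C^3$. The only new point is the Caccioppoli inequality.

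\begin{lemma}\label{ccacc}
Let $v\in W^{2,3}(\mathbb C^3)$ be compactly supported and $L$-Lipschitz, and let $0\le\eta\in C_c^\infty(B_1)$. Then $\int\eta\,\phi_s(Hv)\ge-C(\eta,L)$ for all $s\in\mathbb P$.
\end{lemma}

\begin{proof}
As before, we may assume that $v$ is smooth and $1\le s<\infty$. Let $\mathcal W$ be the family of functions $\tilde w\ge v$ such that $s|Z|^2-\tilde w$ is plurisubharmonic. Let $w$ be its least element. For each $Z_0$, the function $v(Z_0)+L^2/(4s)+s|Z-Z_0|^2$ belongs to $\mathcal W$. Hence
\[
0\le w-v\le L^2/(4s).
\]
For each vector $h$, the family $\mathcal W$ also contains
\[
w(\cdot+h)+L|h|\quad\text{and}\quad\tfrac12\big(w(\cdot+h)+w(\cdot-h)\big)+\|D^2v\|_{L^\infty}|h|^2 .
\]
So $w$ is $L$-Lipschitz and semiconvex. Since $Hw\le sI$, its Laplacian is bounded above, and thus $w\in C^{1,1}$.

By Bedford and Taylor \cite{BT}, the Monge--Amp\`ere measure of a plurisubharmonic envelope vanishes off the contact set. Thus $\det(sI-Hw)=0$ almost everywhere on $\{w>v\}$. On $\{w=v\}$ we have $Hw=Hv$ almost everywhere. Therefore $\det^+(I-Hv/s)\ge\det(I-Hw/s)$, that is,
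\begin{equation}\label{cx}
\phi_s(Hv)\ge\frac s4\Delta(v-w)+\sigma_2(Hw)-\frac{\sigma_3(Hw)}s\qquad\text{a.e.}
\end{equation}

Multiply \eqref{cx} by $\eta$ and integrate. The first term contributes at least $-C(\eta)L^2$. For the other two we use the identity
\[
\int\eta\,(dd^cw)^2\wedge T=-\int dd^c\eta\wedge dw\wedge d^cw\wedge T,
\]
with $T=dd^c|Z|^2$ and with $T=dd^cw$. It gives
\[
\Big|\int\eta\,\sigma_2(Hw)\Big|\le C(\eta)L^2,\qquad
\Big|\int\eta\,\sigma_3(Hw)\Big|\le C(\eta)L^2\int_{B_1}\|Hw\| .
\]
Finally, $sI-Hw\ge0$, and by the divergence theorem its trace has integral at most $C(s+L)$ over $B_1$. So $\int_{B_1}\|Hw\|\le C(s+L)$, and the lemma follows.
\end{proof}

\begin{theorem}\label{complex}
Let $F$ be a unitarily invariant, $(\lambda,\Lambda)$-elliptic operator on Hermitian $3\times3$ matrices. Let $u$ be a bounded viscosity solution of $F(Hu)=0$ in $B_1\subset\mathbb C^3$. Then
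\[
\|u\|_{W^{2,1+\delta}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},
\]
with $\delta=(2K)^{-8}$ and $C$ universal.
\end{theorem}

\begin{proof}
The equation is uniformly elliptic in the real Hessian, and $\tr Hu=\frac14\Delta u$. So the approximation in the proof of Theorem \ref{main} goes through unchanged. The proof of Lemma \ref{apriori} uses $\phi_s$ only for $|s|\ge1$, so Lemma \ref{ccacc} can replace Lemma \ref{cacc} there. This gives an interior bound for $Hu_R$, and hence for $\Delta u_R$, in $L^{1+\delta}$, uniformly in $R$. The Calder\'on--Zygmund inequality for the Laplacian then bounds the full real Hessian, and we let $R\to\infty$.
\end{proof}

\end{document}
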